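\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sing}{\operatorname{sing}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[The critical dimension for $s$-harmonic maps]
{The critical dimension for minimizing $s$-harmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 58E20, 35R11; Secondary: 35B65, 49N60}
\keywords{Fractional harmonic maps, singular set, stable cones,
contribution from infinity, Hardy inequality}

\begin{document}

\begin{abstract}
We study the singular set of minimizing $s$-harmonic maps from a domain of $\R^n$
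into the sphere $S^d$. For every $s\in(0,1)$ and every $d\ge 11$ we determine the first
dimension $n_s$ in which singularities occur, and we prove the sharp bound $n-n_s$ for the
dimension of the singular set. The number $n_s$ takes the values $4,5,6,7$ as $s$
increases. For all $d\ge3$ and all $s$ we obtain the bound $n-4$, which is sharp when
$s$ is small.
\end{abstract}

\maketitle

\section{Introduction}

Let $s\in(0,1)$ and let $\Omega\subset\R^n$ be open and bounded. The $s$-energy in
$\Omega$ of a map $u:\R^n\to S^d\subset\R^{d+1}$ is
\begin{equation}\label{energy}
\cE_s(u;\Omega):=\frac{\gamma_{n,s}}2
\iint_{\R^{2n}\setminus(\R^n\setminus\Omega)^2}
\frac{|u(x)-u(y)|^2}{|x-y|^{n+2s}}\,dx\,dy,
\end{equation}
where $\gamma_{n,s}:=s\,4^s\pi^{-n/2}\,\Gamma(\frac n2+s)/\Gamma(1-s)$ is the normalizing
constant of $(-\Delta)^s$. A map of finite energy is a \emph{minimizing $s$-harmonic map}
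in $\Omega$ if it has least energy among the $S^d$-valued maps that agree with it
outside a compact subset of $\Omega$. Its singular set $\sing(u)$ consists of the points
of $\Omega$ that have no neighborhood in which $u$ is continuous.

Critical points of \eqref{energy} were first studied in \cite{DLR}, for $n=1$ and
$s=1/2$. For this value of $s$ they are the traces of harmonic maps with free boundary
(see \cite{MS}). The partial regularity theory for all $n$ and $s$ is due to Millot, Pegon and
Schikorra \cite{MPS}, who showed that the singular set of a minimizer has Hausdorff
dimension at most $n-2$. When $s=1/2$ and $d\ge2$, Millot and Pegon \cite{MP} obtained the
bound $n-3$. These are the best estimates known to us.

Much more is known for the Dirichlet energy, which corresponds to $s=1$. Schoen and
Uhlenbeck \cite{SU} proved that the singular set has dimension at most $n-4$ if $d\ge3$,
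and at most $n-7$ if $d\ge10$ (see \cite{LW} for intermediate values of $d$). The latter
bound is sharp, because the equator map $(x/|x|,0)$ is minimizing in dimension seven, by a
theorem of J\"ager and Kaul \cite{JK}.

In nonlocal problems the critical dimension may depend on $s$. For instance, when $d=0$
the energy \eqref{energy} is a multiple of the fractional perimeter of \cite{CRS}. In this
case singular cones first appear in dimension eight when the perimeter is close to the
classical one (see \cite{DSTV} and the references therein), but they exist already in dimension
seven for small $s$ (see \cite{DPW,P}, and \cite{T} for a rigidity result in that regime).

The problem that we consider here is to find the critical dimension for $s$-harmonic
maps into spheres. We solve it for all $s\in(0,1)$ when $d\ge11$, and for all $d\ge3$ when
$s\le s_4$. The answer is
\begin{equation}\label{ns}
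n_s:=\begin{cases}
4&\text{if } 0<s\le s_4,\\
5&\text{if } s_4<s\le s_5,\\
6&\text{if } s_5<s\le s_6,\\
7&\text{if } s_6<s<1,
\end{cases}
\end{equation}
where $s_4\approx0.05$, $s_5\approx0.36$ and $s_6\approx0.70$ solve explicit equations
(see Proposition~\ref{P0}). Minimizers are smooth if $n<n_s$, and in general their singular set
has dimension at most $n-n_s$ (see Theorem~\ref{TR}). This bound is attained (see
Example~\ref{EX1}). For $3\le d\le10$ and $s>s_4$ we prove the bound $n-4$, and better
ones for some $s$ (see Corollary~\ref{Cor}), but in general we do not determine the critical
dimension. We have no new result for $d\le2$.

A quantity in our proof has a counterpart in the work of Dipierro, Figalli, Palatucci and
Valdinoci \cite{DFPV} on the fractional perimeter as $s\searrow0$. They showed that the
limit depends on the data outside $\Omega$ only through one number, the contribution from
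infinity. For a map, the corresponding quantity is the vector
\[
\alpha(u):=\lim_{s\searrow0}\frac{2s}{|S^{n-1}|}
\int_{\R^n\setminus B_1}\frac{u(y)}{|y|^{n+2s}}\,dy,
\]
and for $d=0$ the formula in \cite[Theorem 2.5]{DFPV} can be written as
\begin{equation}\label{limit}
\lim_{s\searrow0}\cE_s(u;\Omega)=2\int_\Omega\big(1-\alpha(u)\cdot u\big)\,dx .
\end{equation}
The density on the right hand side of \eqref{limit} also appears in our variations, for every
$s$. Namely, we test the stability of a tangent map $u$ with the fields
\begin{equation}\label{fields}
v_e:=\big(1-\alpha(u)\cdot u\big)\,e-(e\cdot u)\big(u-\alpha(u)\big),\qquad e\in S^d .
\end{equation}
If $\alpha(u)=0$, these are the conformal fields used by Leung \cite{L} and in \cite{SU}.
In \cite{SU} the argument is completed by the Bochner formula, which keeps nonconstant
tangent maps away from the constants. Here this role is played by $\alpha(u)$. The fields
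\eqref{fields} are bounded by $|u-\alpha(u)|$, so the Poincar\'e inequality on $S^{n-1}$ can
be applied with its optimal constant. To reach the exact threshold, we choose $e$ so that
$e\cdot u$ has no spherical harmonics of degree one. We also compute exactly the effect of the
constant part of the kernel, which is the part responsible for \eqref{limit}.

Section~\ref{S2} contains the statements, and the proofs are given in Section~\ref{S3}.

\section{List of the main results}\label{S2}

For $n\ge2$ we set $\beta:=\frac n2-s$ and
$R(x):=2^s\,\Gamma(\frac x2+s)/\Gamma(\frac x2)$, with $R(0):=0$. For integers $\ell\ge0$,
let
\begin{equation}\label{symbols}
\lambda_\ell:=R(\ell)\,R(\ell+2\beta),\qquad h_\ell:=R(\ell+\beta)^2,\qquad
\delta_\ell:=h_\ell-\lambda_\ell .
\end{equation}
If $Y$ is a spherical harmonic of degree $\ell$, extended to $\R^n$ as a $0$-homogeneous
function, then it is classical (see, e.g., \cite{DKK}) that, away from the origin,
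\begin{equation}\label{homog}
(-\Delta)^sY=\lambda_\ell\,|x|^{-2s}\,Y\qquad\text{and}\qquad
(-\Delta)^s\big(|x|^{-\beta}Y\big)=h_\ell\,|x|^{-\beta-2s}\,Y .
\end{equation}
The number $h_0$ is the best constant in the fractional Hardy inequality. Its comparison
with $\lambda_1$ defines the thresholds in \eqref{ns}:

\begin{prop}\label{P0}
For $n\in\{4,5,6\}$ the equation $\lambda_1=h_0$, that is
\[
\frac{\Gamma(\frac12+s)\,\Gamma(\frac{n+1}2)}{\Gamma(\frac12)\,\Gamma(\frac{n+1}2-s)}
=\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2},
\]
has exactly one solution $s_n\in(0,1)$. We have $s_4<s_5<s_6$, and $s_4>\frac1{25}$,
$s_5>\frac13$, $s_6>\frac12$. For all $n\ge2$ and $s\in(0,1)$, the inequality
$\lambda_1>h_0$ holds if and only if $n<n_s$.
\end{prop}

To describe tangent maps, we write
\begin{gather*}
\langle V,W\rangle:=\frac{\gamma_{n,s}}2\iint_{\R^{2n}}
\frac{(V(x)-V(y))\cdot(W(x)-W(y))}{|x-y|^{n+2s}}\,dx\,dy,\\
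\Lambda_u(x):=\gamma_{n,s}\int_{\R^n}\frac{1-u(x)\cdot u(y)}{|x-y|^{n+2s}}\,dy .
\end{gather*}
We say that $u:\R^n\to S^d$ is \emph{stable} if $\Lambda_u\in L^1_{\rm loc}(\R^n)$ and
\begin{equation}\label{stable}
\langle u,V\rangle=0,\qquad \langle V,V\rangle\ge\int_{\R^n}\Lambda_u\,|V|^2\,dx
\end{equation}
for every compactly supported $V\in H^s\cap L^\infty(\R^n;\R^{d+1})$ with $V\cdot u=0$ a.e.
A \emph{stable cone} is a stable map that is $0$-homogeneous. No regularity is assumed.

We prove two rigidity criteria. The first one is suited to small values of $d$:

\begin{prop}\label{P1}
Let $n\ge3$ and $3\le m\le d$. Suppose that
\begin{equation}\label{C1}
m(\lambda_1-h_0)>\frac{n-1}n(h_2-h_0)\quad\text{and}\quad
(m-2)\,h_1>\Big(2m-2+\frac1{m-1}\Big)\delta_1 .
\end{equation}
Then every stable cone $u:\R^n\to S^d$ is constant.
\end{prop}

The second one applies even when $\lambda_1-h_0$ is arbitrarily small. It involves the
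positive constant
\begin{equation}\label{kappa}
\kappa:=\lambda_1\,
\frac{\Gamma(1+s)\,\Gamma(\frac{n+1}2-s)}{\Gamma(1-s)\,\Gamma(\frac{n+1}2+s)}
\left(1-\frac{\Gamma(\frac n2+s)^2}{\Gamma(2s)\,\Gamma(n)}\right).
\end{equation}

\begin{prop}\label{P2}
Let $n\ge2$ and let $k$ be an integer with $3\le k\le d+1-n$. Suppose that
$\lambda_1>h_0$ and
\begin{equation}\label{C2}
(k-3)\,\lambda_2+\Big(2-\frac1{4(k-2)}\Big)\kappa\ge(k-1)\,\lambda_1 .
\end{equation}
Then every stable cone $u:\R^n\to S^d$ is constant.
\end{prop}

By checking these conditions we obtain a Liouville theorem:

\begin{theorem}\label{TL}
Let $s\in(0,1)$. Every stable cone $u:\R^n\to S^d$ is constant in each of the following
cases:
\begin{enumerate}
\item[(i)] $n\le3$ and $d\ge3$;
\item[(ii)] $n<n_s$ and $d\ge11$.
\end{enumerate}
\end{theorem}

To pass from cones to general minimizers we need the following known facts. They are
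the usual consequences of the monotonicity formula, the $\varepsilon$-regularity theorem
and the compactness of minimizers.

\begin{theorem}\label{TMPS}
{\rm(see \cite{MPS}, in particular Section 7, and \cite[Section 3.4]{Si} for the
stratification argument).} Let $u$ be a minimizing $s$-harmonic map in $\Omega$.
\begin{enumerate}
\item[(i)] The map $u$ is of class $C^\infty$ in $\Omega\setminus\sing(u)$.
\item[(ii)] If $x_0\in\Omega$ and $r_i\searrow0$, a subsequence of $u(x_0+r_i\,\cdot)$
converges in $H^s_{\rm loc}(\R^n)$ to a $0$-homogeneous map $\varphi$, called a tangent
map, which is minimizing in every ball. If $x_0+r_ip_i\in\sing(u)$ and $p_i\to p$, then
$p\in\sing(\varphi)$.
\item[(iii)] For each integer $j\ge0$, the set of singular points at which no tangent map is
translation invariant along a $(j+1)$-dimensional subspace has Hausdorff dimension at most $j$.
\end{enumerate}
\end{theorem}

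Our main result is the following:

\begin{theorem}\label{TR}
Let $s\in(0,1)$ and $d\ge3$. Set $N:=n_s$ if $d\ge11$, and $N:=4$ otherwise. Let
$u:\R^n\to S^d$ be a minimizing $s$-harmonic map in $\Omega$. Then:
\begin{enumerate}
\item[(i)] if $n<N$, then $u\in C^\infty(\Omega)$;
\item[(ii)] if $n=N$, then $\sing(u)$ is locally finite in $\Omega$;
\item[(iii)] if $n>N$, then $\sing(u)$ has Hausdorff dimension at most $n-N$.
\end{enumerate}
\end{theorem}

For particular values of $s$, the two criteria give more:

\begin{corollary}\label{Cor}
If $s=1/2$, the conclusions of Theorem~\ref{TR} hold with $N=5$ when $d\ge4$, and with
$N=n_{1/2}=6$ when $d\ge10$. If $s$ is close enough to $1$, they hold with
$N=\min\{d+1,6\}$ for every $d\ge3$.
\end{corollary}

The next example shows that Theorem~\ref{TR} is optimal for all $s$ when $d\ge11$, and
for all $d\ge3$ when $s\le s_4$:

\begin{example}\label{EX1}
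Let $n\ge n_s$ and $d\ge n_s-1$. There is a map $\R^n\to S^d$ that is minimizing in every
bounded open set and whose singular set is a linear subspace of dimension $n-n_s$.
\end{example}

Finally, the second condition in \eqref{stable} is needed in Theorem~\ref{TL}:

\begin{example}\label{EX2}
Let $2\le n<n_s$ and $d\ge n$. There is a nonconstant $0$-homogeneous map $\R^n\to S^d$
of locally finite energy that satisfies the first condition in \eqref{stable}, but not
the second.
\end{example}

\section{Proofs}\label{S3}

\subsection{Proof of Proposition \ref{P0}}

The Beta integral gives, for $x>0$,
\begin{equation}\label{beta}
\frac{\Gamma(x+s)}{\Gamma(x)}
=\frac s{\Gamma(1-s)}\int_0^1(1-t^x)\,t^{s-1}(1-t)^{-1-s}\,dt .
\end{equation}
Thus $R$ is increasing and concave, and $\log R$ is strictly concave. In particular
$\lambda_\ell$ and $h_\ell$ increase with $\ell$. We also note that
\begin{equation}\label{rec}
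R(x+2)=\frac{x+2s}x\,R(x).
\end{equation}
The derivative of $\log(\lambda_1/h_0)=\log R(1)+\log R(1+2\beta)-2\log R(\beta)$ with
respect to $\beta$ is $2(\log R)'(1+2\beta)-2(\log R)'(\beta)<0$. Therefore,
\begin{equation}\label{monon}
\text{for fixed $s$, the ratio $\lambda_1/h_0$ is strictly decreasing in $n$.}
\end{equation}

For $\ell\ge1$ and $0\le j\le\ell$, we regard $L_{\ell,j}:=\log(\lambda_\ell/h_j)$ as a
function of $s$. It vanishes at $s=0$. We claim that
\begin{equation}\label{convex}
\text{if $n\ge3$, then $L_{\ell,j}$ is convex on $[0,1]$.}
\end{equation}
Let $\Psi:=\Gamma'/\Gamma$, $x_j:=\frac j2+\frac n4$ and $\epsilon:=s-\frac n4$. The
function $p:=-\Psi''$ is positive, decreasing and convex, and we have
\begin{equation}\label{derL}
\begin{split}
L_{\ell,j}'&=\Psi(x_\ell+\epsilon)+\Psi(x_\ell-\epsilon)
-\Psi(x_j+\tfrac s2)-\Psi(x_j-\tfrac s2),\\
L_{\ell,j}''&=\frac12\int_{x_j-s/2}^{x_j+s/2}p\;-\int_{x_\ell-\epsilon}^{x_\ell+\epsilon}p .
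\end{split}
\end{equation}
If $\epsilon\le0$, then $L_{\ell,j}''>0$. Otherwise $0<2\epsilon\le s/2$. In this case the
mean of $p$ on the second interval is at most its mean on
$[x_\ell-\frac s2,x_\ell+\frac s2]$, by convexity, and hence at most its mean on the first
interval. This proves \eqref{convex}.

Now let $L:=L_{1,0}$, so that $L(1)=\log\frac{4(n-1)}{(n-2)^2}$. For $n=3$ we have
$L'(0)=1+4\log2-\pi>0$, hence $L>0$ on $(0,1)$. For $n=7$ we have $L(1)<0$, hence $L<0$ on
$(0,1)$. For $n=4$ we have $L'(0)=\frac83-4\log2<-\frac1{10}$. So, by \eqref{monon}, for
$n\in\{4,5,6\}$ the function $L$ is negative for small $s$, while $L(1)>0$. By
\eqref{convex} it has a unique zero $s_n$ in $(0,1)$, and it is positive exactly for
$s>s_n$. The ordering of the $s_n$ and the last assertion of the proposition follow from
\eqref{monon}.

It remains to check the lower bounds. For $n=4$ and $s\le\frac1{25}$, formula \eqref{derL}
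gives
\[
L''\le\tfrac s2\,p(\tfrac12)+\Psi'(\tfrac12)-\Psi'(\tfrac52)\le\tfrac{17}{50}+\tfrac{40}9<5,
\]
so that $L(\frac1{25})<-\frac1{250}+\frac52\cdot\frac1{625}=0$. For $(n,s)=(5,\frac13)$ and
$(n,s)=(6,\frac12)$, the ratio $\lambda_1/h_0$ equals respectively
\[
\frac{2\,\Gamma(\frac56)\,\Gamma(\frac{13}{12})^2}
{\sqrt\pi\,\Gamma(\frac83)\,\Gamma(\frac{17}{12})^2}=0.989\ldots
\qquad\text{and}\qquad
\frac{15\,\Gamma(\frac54)^2}{16\,\Gamma(\frac74)^2}=0.911\ldots
\]
Both numbers are less than $1$, as required.\hfill$\square$

\subsection{Auxiliary observations}

The following remarks reduce the study of stable cones to one inequality on $S^{n-1}$,
namely \eqref{main} below.
\smallskip

\noindent{\bf Observation 1.} A map that is minimizing in every ball is stable.

Indeed, let $V$ be as in \eqref{stable} and $u_t:=(u+tV)/\sqrt{1+t^2|V|^2}$. Then
$u_t-u=tV-\frac{t^2}2|V|^2u+O(t^3)$ in $H^s(\R^n)$. So the energy in a large ball changes by
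\[
2t\langle u,V\rangle+t^2\big(\langle V,V\rangle-\langle u,|V|^2u\rangle\big)+O(t^3).
\]
For a scalar function $\phi$ we have
\begin{equation}\label{normal}
\big(u(x)-u(y)\big)\cdot\big(\phi(x)u(x)-\phi(y)u(y)\big)
=\big(\phi(x)+\phi(y)\big)\big(1-u(x)\cdot u(y)\big).
\end{equation}
Hence $\langle u,|V|^2u\rangle=\int\Lambda_u|V|^2$, and \eqref{stable} follows.
\smallskip

\noindent{\bf Observation 2.} Let $m<n$, write $x=(x_1,x_2)\in\R^m\times\R^{n-m}$, and
let $U(x):=u(x_1)$. Then $U$ is stable in $\R^n$ if and only if $u$ is stable in $\R^m$.

To see this, we note that the integral of $\gamma_{n,s}|x|^{-n-2s}$ in $x_2$ is
$\gamma_{m,s}|x_1|^{-m-2s}$. Thus $\Lambda_U(x)=\Lambda_u(x_1)$, and for compactly supported
$V\in H^s\cap L^\infty$ we have
\begin{equation}\label{slice}
\langle U,V\rangle=\Big\langle u,\int V(\cdot,x_2)\,dx_2\Big\rangle,\qquad
\langle V,V\rangle\ge\int\big\langle V(\cdot,x_2),V(\cdot,x_2)\big\rangle\,dx_2 .
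\end{equation}
The inequality holds because $\langle V,V\rangle=\int|\xi|^{2s}|\widehat V|^2\,d\xi$ and
$|\xi|\ge|\xi_1|$. So the stability of $u$ implies that of $U$. Conversely, we test
\eqref{stable} for $U$ with $V_0(x_1)\,\eta(x_2/M)$, where $\eta\ge0$ is a smooth cutoff with
$\int\eta^2=1$. We divide by $M^{n-m}$ and let $M\to\infty$, using that
\[
\int\big(|\xi_1|^2+M^{-2}|\xi_2|^2\big)^s\,|\widehat V_0(\xi_1)|^2\,
|\widehat\eta(\xi_2)|^2\,d\xi\longrightarrow\langle V_0,V_0\rangle .
\]
\smallskip

\noindent{\bf Observation 3.} Let $n\ge2$. From now on, integrals on $S^{n-1}$ and the $L^2$ norm
$\|\cdot\|$ refer to the uniform probability measure. In double integrals a prime denotes
evaluation at the second point. We define
\[
G(t,\omega,\omega'):=\gamma_{n,s}\,|S^{n-1}|\,
\big(2\cosh t-2\,\omega\cdot\omega'\big)^{-\frac n2-s}
\]
and three positive kernels on the sphere,
\[
K:=\int_\R\cosh(\beta t)\,G\,dt,\qquad J:=\int_\R G\,dt,\qquad D:=K-J .
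\]
The kernel $D$ is integrable, and we write $Dv:=\int D\,v'\,d\omega'$. We also set
\begin{gather*}
\cK(v,w):=\frac12\iint(v-v')\cdot(w-w')\,K,\qquad \cK(v):=\cK(v,v),\\
\cJ(v):=\frac12\iint|v-v'|^2J,\qquad \cD(v):=\iint v\cdot v'\,D .
\end{gather*}
In the coordinates $x=e^\tau\omega$, $y=e^{\tau'}\omega'$ we have
\begin{equation}\label{polar}
\gamma_{n,s}\frac{dx\,dy}{|x-y|^{n+2s}}
=|S^{n-1}|\,e^{\beta(\tau+\tau')}\,G(\tau-\tau',\omega,\omega')\,
d\tau\,d\tau'\,d\omega\,d\omega' .
\end{equation}
Therefore \eqref{homog} says that $\int(Y-Y')K\,d\omega'=\lambda_\ell Y$ and
$\int(YK-Y'J)\,d\omega'=h_\ell Y$, in the principal value sense. It follows that
$DY=\delta_\ell Y$, and in particular $\int D\,d\omega'=\delta_0=h_0$. If $v=\sum v_\ell$
is the expansion in spherical harmonics, then
\begin{equation}\label{spectral}
\cK(v)=\sum_\ell\lambda_\ell\|v_\ell\|^2,\quad
\cJ(v)=\sum_\ell(h_\ell-h_0)\|v_\ell\|^2,\quad
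\cD(v)=\sum_\ell\delta_\ell\|v_\ell\|^2 .
\end{equation}

The kernel $D$ is smallest at $\omega'=-\omega$. There, the substitution $r=e^t$ turns
$K$ and $J$ into Beta integrals, and gives
\[
\min D=\gamma_{n,s}\,|S^{n-1}|\,
\frac{\Gamma(2s)\Gamma(n)-\Gamma(\frac n2+s)^2}{\Gamma(n+2s)}.
\]
By the duplication formula, this is the constant in \eqref{kappa}. Hence
\begin{equation}\label{lower}
K\ge D\ge\kappa>0 .
\end{equation}
\smallskip

\noindent{\bf Observation 4.} Let $n\ge3$. The kernel $(1-\omega\cdot\omega')J$ is
integrable, and we call $b_\ell$ its eigenvalue on spherical harmonics of degree $\ell$.
We claim that
\begin{equation}\label{decr}
\text{the sequences $\delta_\ell$ and $b_\ell$ are positive and nonincreasing.}
\end{equation}
Put $w:=|\omega-\omega'|^2=2-2\,\omega\cdot\omega'$. By the Funk--Hecke formula, the
eigenvalues of the kernel $e^{-\rho w}$, with $\rho>0$, are proportional to the Bessel
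functions $I_{\ell+n/2-1}(2\rho)$, which are positive and decreasing in $\ell$. By
Bernstein's theorem, it is then enough to show that $D$ and $wJ$ are completely monotone
functions of $w$. This is clear for $D$, since $G$ is a multiple of
$(w+4\sinh^2\frac t2)^{-n/2-s}$. For $wJ$, the substitution $2\sinh\frac t2=r\sqrt w$ gives
\[
wJ=\gamma_{n,s}\,|S^{n-1}|\;w^{\frac{3-n}2-s}
\int_\R(1+r^2)^{-\frac n2-s}\Big(1+\frac{wr^2}4\Big)^{-\frac12}dr ,
\]
which is a product of completely monotone functions. This proves \eqref{decr}.

Let $P_1(t)=t$ and $P_2(t)=(nt^2-1)/(n-1)$ be the zonal harmonics of degree one and two.
Since $(1-t)^2=2(1-P_1)-\frac{n-1}n(1-P_2)$, we also have
\begin{equation}\label{B}
B:=b_0-b_1=\int(1-\omega\cdot\omega')^2J\,d\omega'=2(h_1-h_0)-\frac{n-1}n(h_2-h_0).
\end{equation}
\smallskip

\noindent{\bf Observation 5.} Let $u$ be a stable cone in $\R^n$, with $n\ge2$. On the
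sphere we set
\[
c:=u\cdot u',\qquad \Lambda:=\int(1-c)\,K\,d\omega' .
\]
By \eqref{polar}, $\Lambda_u(x)=|x|^{-2s}\Lambda(x/|x|)$, so that
$\cK(u)=\int\Lambda<\infty$. We claim that, for bounded $v:S^{n-1}\to\R^{d+1}$ with
$\cK(v)<\infty$,
\begin{gather}
\cK(u,v)=\int\Lambda\,u\cdot v,\label{EL}\\
\cK(v)-\int\Lambda\,|v|^2+\cD(v)\ge0\qquad\text{if } v\cdot u=0 .\label{ST}
\end{gather}

We first assume that $v\cdot u=0$, and we use the ground state substitution of \cite{FLS}.
Let $V=e^{-\beta\tau}W$, where $W$ is bounded and compactly supported in $\tau$. With
$t=\tau-\tau'$,
\[
e^{\beta(\tau+\tau')}|V-V'|^2=|W-W'|^2+(e^{-\beta t}-1)|W|^2+(e^{\beta t}-1)|W'|^2 .
\]
We integrate against $G$ over $\{|t|>\varepsilon\}$ and let $\varepsilon\to0$. This gives
\[
\frac{\langle V,V\rangle}{|S^{n-1}|}=\frac12\iint|W-W'|^2\,G+h_0\int|W|^2 ,
\]
where the integrals are over $\R\times S^{n-1}$. We choose $W=\eta(\tau/M)\,v(\omega)$,
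with $0\le\eta\in C^\infty_c(\R)$ and $\int\eta^2=1$. Since
$\iint t^2G\,dt\,d\omega'<\infty$, the triangle inequality yields
\[
\Big(\frac12\iint|W-W'|^2\,G\Big)^{1/2}\le\big(M\cJ(v)\big)^{1/2}+O(M^{-1/2}).
\]
Thus $V$ is admissible in \eqref{stable}. Dividing the inequality there by $M$ and letting
$M\to\infty$, we obtain $\cJ(v)+h_0\|v\|^2\ge\int\Lambda|v|^2$. By \eqref{spectral}, this
is \eqref{ST}.

Next, we integrate first in $\tau,\tau'$ in the identity $\langle u,V\rangle=0$. By
\eqref{polar}, its left hand side is a positive multiple of $\cK(u,v)$. So \eqref{EL} holds
when $v\cdot u=0$. By \eqref{normal} it also holds when $v$ is parallel to $u$, and
therefore it holds in general.
\smallskip

\noindent{\bf Observation 6.} For a stable cone, $\alpha(u)$ is the mean of $u$ on
$S^{n-1}$. We write
\[
a:=\alpha(u),\quad y:=u-a,\quad q:=|a|,\quad \sigma:=\|y\|^2=1-q^2,\quad
\psi:=1-a\cdot u=u\cdot y .
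\]
The cone is constant if and only if $\sigma=0$. For $e\in S^d$ let $f:=e\cdot u$ and
$g:=e\cdot y$. The field in \eqref{fields} is $v_e=\psi e-fy$, and $v_e\cdot u=0$. We claim
that
\begin{equation}\label{main}
0\le\cD(v_e)-\cK(u)+\frac12\iint(2+c)\,(g-g')^2\,K
\end{equation}
and that, pointwise,
\begin{equation}\label{size}
|v_e|^2\le|y|^2-g^2 .
\end{equation}

Consider the form $Q(v,w):=\cK(v,w)-\int\Lambda\,v\cdot w$, on scalar or vector valued
functions. By \eqref{EL}, each component of $u$ lies in its kernel. The difference
$v_e-(e-fu)=fa-(a\cdot u)e$ is linear in $u$, so that
\[
Q(v_e,v_e)=Q(e-fu,e-fu)=Q(1,1)-2Q(1,f^2)+Q(fu,fu).
\]
Here $Q(1,1)=-\cK(u)$, and $Q(1,f^2)=-\int\Lambda f^2=-\cK(f)$ by \eqref{EL}. Moreover
\[
|fu-f'u'|^2=c\,(f-f')^2+(f^2+f'^2)(1-c),
\]
whence $Q(fu,fu)=\frac12\iint c\,(f-f')^2K$. Since $f-f'=g-g'$, inequality \eqref{main}
follows from \eqref{ST}.

Finally, let $y^\perp:=y-ge$. Then $v_e=(u\cdot y^\perp)\,e-fy^\perp$ and
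$(u\cdot y^\perp)^2\le(1-f^2)|y^\perp|^2$. Thus $|v_e|^2\le|y^\perp|^2$, which is
\eqref{size}.

\subsection{Proof of Proposition \ref{P1}}

We sum \eqref{main} over an orthonormal basis of $\R^{d+1}$. We have
\[
\sum_e(g-g')^2=2(1-c),\qquad \sum_e v_e\cdot v_e'=(d-1)\,\psi\psi'+c\,y\cdot y' ,
\]
and therefore
\[
0\le(d-1)\big(\cD(\psi)-\cK(u)\big)+\iint c\,(1-c)\,K+\iint c\;y\cdot y'\,D .
\]
Since $K=J+D$ and $1-c+y\cdot y'=\frac12(|y|^2+|y'|^2)$, this becomes
\begin{equation}\label{sum}
0\le(d-1)\big(\cD(\psi)-\cK(u)\big)+\iint c\,(1-c)\,J+\int|y|^2\,u\cdot Du .
\end{equation}
We estimate the three terms in turn. Let $z:=a\cdot y$. This function has zero mean, and
\[
\psi=\sigma-z,\qquad |y|^2=\sigma-2z,\qquad \|z\|^2\le q^2\sigma .
\]

Condition \eqref{C1} implies that $\lambda_1>h_0$. So, by \eqref{spectral} and \eqref{decr},
\[
\cD(\psi)\le h_0\sigma^2+\delta_1q^2\sigma\le h_0\sigma\le\lambda_1\sigma\le\cK(u).
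\]
In particular, \eqref{sum} remains true with $m$ in place of $d$. Using that
$\cK(u)=\cJ(u)+h_0\sigma-\cD(y)$, we also get
\begin{equation}\label{I}
\cD(\psi)-\cK(u)\le-\cJ(u)-(h_0-\delta_1)\,q^2\sigma+\cD(y).
\end{equation}

For the second term, \eqref{decr} gives
\[
\iint(1-c)(1-\omega\cdot\omega')\,J=\sum_{\ell\ge1}(b_0-b_\ell)\|u_\ell\|^2\ge B\sigma .
\]
By \eqref{B} and the Cauchy--Schwarz inequality, $\iint(1-c)^2J\ge B\sigma^2$. Hence
\begin{equation}\label{II}
\iint c\,(1-c)\,J=\cJ(u)-\iint(1-c)^2J\le\cJ(u)-B\sigma^2 .
\end{equation}

For the third term, let $\zeta:=\delta_1y-Dy$. By \eqref{decr},
\[
\|\zeta\|^2=\sum_{\ell\ge1}(\delta_1-\delta_\ell)^2\|u_\ell\|^2
\le\delta_1\big(\delta_1\sigma-\cD(y)\big).
\]
Since $Du=h_0a+\delta_1y-\zeta$, we have
$u\cdot Du=h_0(q^2+z)+\delta_1(\sigma-z)-u\cdot\zeta$. Consequently,
\begin{equation}\label{III}
\begin{split}
\int|y|^2\,u\cdot Du
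&=\sigma\,\cD(u)-2(h_0-\delta_1)\|z\|^2+2\int z\,u\cdot\zeta\\
&\le h_0q^2\sigma+\delta_1\sigma^2+2\,\|z\|\,\|\zeta\|\\
&\le h_0q^2\sigma+\delta_1\sigma^2+\frac{\delta_1q^2\sigma}{m-1}
+(m-1)\big(\delta_1\sigma-\cD(y)\big).
\end{split}
\end{equation}

We insert \eqref{I}, \eqref{II} and \eqref{III} into \eqref{sum}, with $m$ in place of $d$.
The terms containing $\cD(y)$ cancel. We then use $\cJ(u)\ge(h_1-h_0)\sigma$, formula
\eqref{B}, and the identity $\sigma=\sigma^2+q^2\sigma$. The result is
\begin{align*}
0\le{}&-\Big[m(\lambda_1-h_0)-\frac{n-1}n(h_2-h_0)\Big]\sigma^2\\
&-\Big[(m-2)h_1-\Big(2m-2+\frac1{m-1}\Big)\delta_1\Big]q^2\sigma .
\end{align*}
Both brackets are positive by \eqref{C1}, and so $\sigma=0$.\hfill$\square$

\subsection{Proof of Proposition \ref{P2}}

We separate the constant $\kappa$ from the kernels in \eqref{main}. By \eqref{lower}, the
kernel $D-\kappa$ is nonnegative, and its integral is $h_0-\kappa$. The mean of $v_e$ is
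$\sigma e-\int gy$. Hence, by \eqref{size},
\[
\cD(v_e)\le(h_0-\kappa)\big(\sigma-\|g\|^2\big)
+\kappa\Big(\sigma^2-2\sigma\|g\|^2+\Big|\int gy\Big|^2\Big).
\]
Since $g$ has zero mean,
\[
\frac12\iint(1-c)(g-g')^2=\int g^2\psi+\Big|\int gy\Big|^2
\ge(1-q)\|g\|^2+\Big|\int gy\Big|^2 .
\]
We write $2+c=3-(1-c)$ in \eqref{main} and use $K\ge\kappa$. The terms $|\int gy|^2$
cancel, and we are left with
\begin{equation}\label{one}
0\le h_0\big(\sigma-\|g\|^2\big)-\cK(u)+3\,\cK(g)
-\kappa\Big(q^2\sigma+(2\sigma-q)\|g\|^2\Big).
\end{equation}

The linear map $\R^{d+1}\ni e\mapsto\int(e\cdot u)\,\omega\,d\omega\in\R^n$ has a kernel of
dimension at least $k$. We take orthonormal vectors $e_1,\dots,e_k$ in this kernel, and we
set
\[
F:=(e_1\cdot y,\dots,e_k\cdot y),\qquad \phi:=\|F\|^2\le\sigma .
\]
Then $F$ contains only spherical harmonics of degree at least two. The remaining components
of $y$ have zero mean. So, by \eqref{spectral},
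\[
\cK(F)\ge\lambda_2\,\phi,\qquad \cK(u)\ge\cK(F)+\lambda_1(\sigma-\phi).
\]
Also, since $\phi\le\sigma=1-q^2$,
\[
kq^2\sigma+(2\sigma-q)\,\phi\ge\big(2+(k-2)q^2-q\big)\phi\ge\Big(2-\frac1{4(k-2)}\Big)\phi .
\]
We sum \eqref{one} over $e_1,\dots,e_k$ and use these three inequalities. We obtain
\[
0\le-(\lambda_1-h_0)(k\sigma-\phi)
-\Big[(k-3)\lambda_2+\Big(2-\frac1{4(k-2)}\Big)\kappa-(k-1)\lambda_1\Big]\phi .
\]
The bracket is nonnegative by \eqref{C2}, and $k\sigma-\phi\ge(k-1)\sigma$. As
$\lambda_1>h_0$, we conclude that $\sigma=0$.\hfill$\square$

\subsection{Proof of Theorem \ref{TL}(i)}

By Observation 2 we may assume that $n=3$. We apply Proposition~\ref{P1} with $m=3$.
Condition \eqref{C1} then reads
\begin{equation}\label{three}
9\lambda_1>7h_0+2h_2\qquad\text{and}\qquad 9\lambda_1>7h_1 .
\end{equation}

By \eqref{derL} we have $L_{1,1}'(\frac12)=0$. So, by \eqref{convex}, the ratio
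$\lambda_1/h_1$ is smallest at $s=\frac12$, where it equals $8/\pi^2>7/9$. This proves
the second inequality in \eqref{three}.

As for the first one, \eqref{derL} gives $L_{3,2}'(0)=\frac56+4\log2-\pi>\frac9{20}$. Using
\eqref{convex} and \eqref{rec}, we find
\[
\frac{\lambda_3}{h_2}\ge e^{9s/20}\ge1+\frac{9s}{20}+\frac{s^2}{10},\qquad
\frac{\lambda_1}{\lambda_3}=\frac{2-s}{2(1+2s)},\qquad
\frac{h_0}{h_2}=\Big(\frac{3-2s}{3+2s}\Big)^2 .
\]
Therefore
\begin{align*}
&\frac{2(1+2s)(3+2s)^2}{9h_2}\,\big(9\lambda_1-7h_0-2h_2\big)\\
&\qquad\ge(2-s)(3+2s)^2\Big(1+\frac{9s}{20}+\frac{s^2}{10}\Big)
-2(1+2s)\Big(9-\frac{20s}3+4s^2\Big)\\
&\qquad=\frac{13}{30}s+\frac{1393}{60}s^2-\frac{203}{10}s^3-\frac{11}5s^4-\frac25s^5 .
\end{align*}
This is positive for $s\in(0,1)$, because
$\frac{1393}{60}>23>\frac{203}{10}+\frac{11}5+\frac25$.\hfill$\square$

\subsection{Proof of Theorem \ref{TL}(ii)}

By Observation 2 we may assume that $n=n_s-1$, and by part (i) that $n\in\{4,5,6\}$. Then
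$s>s_n$ and $\lambda_1>h_0$. We apply Proposition~\ref{P2} with $k:=12-n$, so it only
remains to verify \eqref{C2}.

We consider the function
\[
\varrho(s):=\frac{R(2)}{R(1)}=\frac{\sqrt\pi\,\Gamma(1+s)}{\Gamma(\frac12+s)} .
\]
It is increasing and concave, by \eqref{beta} with exponent $\frac12$. Moreover
$\varrho(0)=1$, $\varrho(\frac13)=1.402\ldots>\frac75$ and $\varrho(\frac12)=\frac\pi2$.
By the concavity of $\log R$ and \eqref{rec},
\begin{equation}\label{ratio}
\frac{\lambda_2}{\lambda_1}=\varrho(s)\,\frac{R(2+2\beta)}{R(1+2\beta)}
\ge\varrho(s)\Big(\frac{n+1}{n+1-2s}\Big)^{1/2}
\ge\varrho(s)\Big(1+\frac s{n+1}\Big).
\end{equation}

Let $n=6$, so that $k=6$ and $s>\frac12$. Then
$\lambda_2/\lambda_1\ge\frac\pi2\cdot\frac{15}{14}>\frac53$, which gives \eqref{C2}.

Let $n=5$, so that $k=7$ and $s>\frac13$. If $s\ge\frac12$, then
$\lambda_2/\lambda_1>\frac32$, which is enough. If $s<\frac12$, then $\Gamma(2s)\ge1$ and
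$\Gamma(\frac52+s)\le2$. So \eqref{kappa} gives
\[
\frac\kappa{\lambda_1}\ge\frac{(1-s)(2-s)}{(1+s)(2+s)}\cdot\frac56\ge\frac16 ,
\]
and \eqref{C2} follows from $4\cdot\frac75\cdot\frac{19}{18}+\frac{39}{20}\cdot\frac16>6$.

Let $n=4$, so that $k=8$ and $s>\frac1{25}$. If $s\ge\frac13$, then
$\lambda_2/\lambda_1>\frac75$, which is enough. Suppose that $s<\frac13$. By concavity
$\varrho(s)\ge1+\frac65s$, and so \eqref{ratio} gives $\lambda_2/\lambda_1\ge1+\frac75s$.
The function $A(x):=\Gamma(x+s)/\Gamma(x-s)$ is log-concave for $x\ge1$, whence
\[
\frac{A(1)}{A(\frac52)}\ge\frac{A(1)}{A(2)}\left(\frac{A(\frac32)}{A(\frac52)}\right)^{1/2}
=\frac{1-s}{1+s}\Big(\frac{3-2s}{3+2s}\Big)^{1/2}
\ge\frac{1-s}{1+s}\Big(1-\frac{2s}3\Big).
\]
Since $\Gamma(1+s)^2\le\Gamma(1+2s)$, the last factor in \eqref{kappa} is at least
$1-\frac s3(1+s)^2$. Consequently
\[
\frac\kappa{\lambda_1}\ge\Big(1-\frac{2s}3\Big)\Big(\frac{1-s}{1+s}-\frac s3\Big)
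\ge\Big(1-\frac{2s}3\Big)\Big(1-\frac{7s}3\Big)\ge1-3s .
\]
We conclude that
\[
5\,\frac{\lambda_2}{\lambda_1}+\frac{47}{24}\,\frac\kappa{\lambda_1}
\ge7+\frac{9s}8-\frac1{24}>7,
\]
and \eqref{C2} holds in this case too.\hfill$\square$

\subsection{Proof of Theorem \ref{TR}}

We use Federer's dimension reduction. The only property of $N$ that we need is the
following one, given by Theorem~\ref{TL}:
\begin{equation}\label{hyp}
\text{every stable cone $\R^{N-1}\to S^d$ is constant.}
\end{equation}
By Theorem~\ref{TMPS}(ii) and Observation 1, a tangent map at a singular point of a
minimizer is a nonconstant stable cone. By \eqref{hyp} and Observation 2, such a map cannot
be a function of $N-1$ or fewer variables, in any orthonormal coordinates.

If $n<N$, it follows that there are no singular points, and (i) is a consequence of
Theorem~\ref{TMPS}(i). If $n>N$, we obtain (iii) from Theorem~\ref{TMPS}(iii) with $j=n-N$.

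Let $n=N$, and suppose that singular points $x_i\ne x_0$ converge to $x_0\in\Omega$. Taking
$r_i:=|x_i-x_0|$ in Theorem~\ref{TMPS}(ii), we find a tangent map $\varphi$ that is
singular at a unit vector $p$. By homogeneity, for fixed $x$ and $t$ and small $r>0$,
\[
\varphi\big(p+r(x+tp)\big)=\varphi\Big(p+\frac{rx}{1+rt}\Big).
\]
Hence a tangent map of $\varphi$ at $p$ is invariant in the direction $p$. It is then a
function of $N-1$ variables, which we have excluded. This proves (ii).\hfill$\square$

\subsection{Proof of Corollary \ref{Cor}}

It suffices to check \eqref{hyp} in each case.

For $s=\frac12$ and $n=4$ we have $\lambda_1=\frac32$, $h_0=1.094\ldots$,
$h_1=2.056\ldots$ and $h_2=\frac{25}9h_0$. With $m=4$, condition \eqref{C1} amounts to
$h_0<\frac98$ and $h_1<\frac{57}{26}$, and both inequalities hold.

For $s=\frac12$ and $n=5$ we have $h_0=\frac\pi2$, $\lambda_1=\frac{16}{3\pi}$ and
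$\lambda_2=\frac{15\pi}{16}$. Thus $\lambda_1>h_0$, so that $n_{1/2}=6$, and
$3\lambda_2>5\lambda_1$. Proposition~\ref{P2} applies with $k=6$, that is, for $d\ge10$.

At $s=1$ the formulas \eqref{symbols} give $\lambda_1=n-1$ and
$h_\ell=(\ell+\frac n2-1)^2$. For $n=m=4$, condition \eqref{C1} reads $8>6$ and
$8>\frac{19}3$. For $n=m=5$, it reads $\frac{35}4>8$ and $\frac{75}4>\frac{297}{16}$. By
continuity, \eqref{C1} holds in both cases for $s$ close to $1$. The case $d=3$ is contained
in Theorem~\ref{TR}.\hfill$\square$

\subsection{Construction of Example \ref{EX1}}

We adapt the classical argument for the equator map (see \cite{JK}). For $m\ge2$ and
$d\ge m-1$, let $u_*:\R^m\to S^d$ be the map $x/|x|$, followed by the inclusion of
$S^{m-1}$ into $S^d$. In this subsection, $\lambda_1$ and $h_0$ are computed in dimension
$m$. We recall the sharp Hardy inequality (see \cite{H,FLS}):
\begin{equation}\label{hardy}
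\langle w,w\rangle\ge h_0\int_{\R^m}\frac{|w|^2}{|x|^{2s}}\,dx
\qquad\text{for all } w\in H^s(\R^m).
\end{equation}
By \eqref{homog} we have $\Lambda_{u_*}=\lambda_1|x|^{-2s}$, which is locally integrable,
and
\begin{equation}\label{weak}
\langle u_*,w\rangle=\lambda_1\int_{\R^m}\frac{u_*\cdot w}{|x|^{2s}}\,dx
\end{equation}
for $w\in C^\infty_c(\R^m\setminus\{0\})$. Since $m>2s$, these functions are dense in
$H^s(\R^m)$. So, by \eqref{hardy}, formula \eqref{weak} extends to all compactly supported
$w\in H^s(\R^m)$.

We now take $m:=n_s$ and $U(x_1,x_2):=u_*(x_1)$ on $\R^m\times\R^{n-m}$. Let $U+w$ be a
competitor with finite energy in a bounded open set $\Omega$. Then $w\in H^s\cap L^\infty$
has compact support, and $2\,U\cdot w=-|w|^2$. By \eqref{slice}, \eqref{weak} and
\eqref{hardy},
\[
\cE_s(U+w;\Omega)-\cE_s(U;\Omega)=2\langle U,w\rangle+\langle w,w\rangle
\ge(h_0-\lambda_1)\int_{\R^n}\frac{|w|^2}{|x_1|^{2s}}\,dx .
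\]
The right hand side is nonnegative by Proposition~\ref{P0}. Thus $U$ is minimizing, and its
singular set is $\{0\}\times\R^{n-n_s}$.\hfill$\square$

\subsection{Construction of Example \ref{EX2}}

We take the map $u_*$ above, with $m=n$. It satisfies the first condition in
\eqref{stable}, by \eqref{weak}. Since $d\ge n$, there is a constant unit vector $v$
orthogonal to its image. For this $v$ the left hand side of \eqref{ST} equals
$h_0-\lambda_1$, which is negative by Proposition~\ref{P0}. Hence $u_*$ is not
stable.\hfill$\square$

\end{document}
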